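\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bb}{\mathbf b}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The bilinear Hilbert transform near $L^1$]
{The bilinear Hilbert transform and its commutators near $L^1$: A double logarithmic threshold}
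\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the bilinear Hilbert transform satisfies no weak type estimate on $L^1\times L^q$. Its defining integral can diverge almost everywhere when one function is continuous and the other lies in a prescribed Orlicz class of growth $o(t\log\log t)$. In the other direction, we prove a weak type estimate on $L(\log\log L)^{10}\times L^q$ for $q\ge2$, where earlier results lost a power of a single logarithm. We also find the end-point behavior of all the commutators with $BMO$ functions, again up to a power of the double logarithm.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The aim of this paper is to find out how close to $L^1$ one can take an argument of the bilinear Hilbert transform
$$
H(f,g)=\lim_{\varepsilon\to0}H_\varepsilon(f,g),
\qquad
H_\varepsilon(f,g)(x)=\int_{|t|>\varepsilon}f(x-t)g(x+t)\,\frac{dt}{t},
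$$
and of its commutators with $BMO$ functions.

Lacey and Thiele \cite{LT1,LT2} proved that $H$ maps $L^p\times L^q$ into $L^r$ when $1<p,q\le\infty$, $1/r=1/p+1/q$ and $2/3<r<\infty$. Lacey \cite{La} showed that the limit then exists almost everywhere. Sparse and weighted bounds are due to Culiuc, Di Plinio and Ou \cite{CDO}. B\'enyi, Martell, Moen, Stachura and Torres \cite{BMMST} turned these into bounds for the commutators, using the Cauchy integral trick of Coifman, Rochberg and Weiss \cite{CRW}. They single out end-point results as the exception to their principle that commutator estimates follow from weighted ones.

For $H$, the end-point $p=1$ has been unclear even without commutators. Bilinear Calder\'on--Zygmund operators map $L^1\times L^q$ into $L^{q/(q+1),\infty}$; see \cite{GT}. Substitutes for $H$ were found by Bilyk and Grafakos \cite{BG}, by Carro, Grafakos, Martell and Soria \cite{CGMS}, and by Di Plinio and Thiele \cite{DPT}; see also \cite{DD} for the Walsh model and \cite{DF} for quantitative sparse bounds. At $p=1$ these results lose a power of a logarithm. (The double logarithm in \cite{DPT} concerns the open segment $r=2/3$, $1<p,q<2$.) To our knowledge, no loss at all had been shown to be necessary. We prove that there is a loss, and that it is doubly logarithmic.

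\begin{theorem}\label{thm:main}
\

\noindent$(a)$ Let $\Phi$ be a Young function with $\Phi(t)=o(t\log\log t)$ as $t\to\infty$. There are $f\in L^\Phi[0,1]$ and a continuous, compactly supported $g$ such that
$$
\limsup_{\varepsilon\to0}|H_\varepsilon(f,g)(x)|=\infty
\qquad\text{for almost every }x\in[0,1].
$$
Moreover, $H$ is not bounded from $L^1\times L^q$ to $L^{r,\infty}$ for any $1\le q\le\infty$ and $r>0$.

\smallskip

\noindent$(b)$ Let $2\le q\le\infty$ and $1/r=1+1/q$. For bounded, compactly supported $f$ and $g$, with $f$ supported in $[0,1]$,
$$
\|H(f,g)\|_{L^{r,\infty}[0,1]}\le C\,\|f\|_{L(\log\log L)^{10}[0,1]}\,\|g\|_{L^q}.
$$
\end{theorem}

Part $(b)$ separates $H$ from Carleson's operator, which is usually treated by the same methods: by Konyagin's theorem \cite{Kon}, Fourier series can diverge everywhere in $L(\log L)^a$ for each $a<1/2$. The closest earlier result to part $(a)$ that we know is that of Assani and Buczolich \cite{AB}, on an ergodic bilinear maximal function on $L^1\times L^1$. Positive averages cannot account for $(a)$, since for bounded $g$ they are dominated by the Hardy--Littlewood maximal function of $f$.

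Behind part $(b)$ is the following sparse bound, which we write in terms of the maximal function
$$
\cM_{p_1,p_2,p_3}(f_1,f_2,f_3)(x)=\sup_{I\ni x}\prod_{j=1}^3\Big(\fint_I|f_j|^{p_j}\Big)^{1/p_j}.
$$

\begin{theorem}\label{thm:sparse}
There is an absolute constant $C$ such that, for $1<p\le2$ and $f,g,h\in L^3(\R)$,
$$
\Big|\int_\R H(f,g)\,h\,dx\Big|\le C\,(\log p')^7\,\big\|\cM_{p,2,2}(f,g,h)\big\|_{L^1}.
$$
\end{theorem}

The Cauchy integral trick applies to this inequality. For the commutator of order $\alpha=(\alpha_1,\alpha_2)$, we find that the worst weak type norm on $L^p\times L^q$, $q>2$, lies between multiples of $(p')^{\alpha_1}\log p'$ and $(p')^{\alpha_1}(\log p')^7$ as $p\to1$; see Theorem \ref{thm:comm} and Corollary \ref{cor:orlicz}.

The idea of the upper bound is the following. If $f$ has averages at most $1$ and height $e^D$, the usual analysis has to deal with $e^{CD}$ frequencies and loses a power of $D$. But the frequencies at which $f$ is large are close to signed sums of only $D^C$ numbers. This is a multiscale form of Chang's lemma \cite{Ch} from additive combinatorics, and we prove it with Riesz products, as is customary for that lemma. The differences of such sums occupy only $D^C$ dyadic scales, and we lose only a power of the logarithm of this number. The last step uses a Rademacher--Menshov decomposition, as in Bourgain's multi-frequency lemma \cite{Bou}, and projections modeled on the multi-frequency Calder\'on--Zygmund decomposition of Nazarov, Oberlin and Thiele \cite{NOT}. We work in the framework of Do and Thiele \cite{DoT}, and we take from \cite{DPT} the use of wave packets with subexponential decay.

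The counterexample, like Kolmogorov's \cite{Kol}, aligns the singularities created by many point masses. Here the alignment is produced by taking $g$ to be a lacunary product.

We do not determine the exact power of the double logarithm. The upper bounds are proved only for $q\ge2$, and not for the maximal truncations.

Section \ref{sec:prelim} contains the definitions and the basic wave packet estimates. Theorem \ref{thm:sparse} is proved in Section \ref{sec:general}, and Theorem \ref{thm:main}$(a)$ in Section \ref{sec:example}. Commutators and Theorem \ref{thm:main}$(b)$ are treated in Section \ref{sec:applications}.

\section{Preliminaries}\label{sec:prelim}

We write $M$ for the uncentered Hardy--Littlewood maximal operator, $M_pf=(M|f|^p)^{1/p}$, and $\hat f(\zeta)=\int f(x)e^{-i\zeta x}dx$. For a function $\psi$ we let $\psi_t(x)=t^{-1}\psi(x/t)$.

\subsection{Commutators}
For $\bb=(b_1,b_2)\in BMO^2$ and a multi-index $\alpha=(\alpha_1,\alpha_2)$, the commutator $[H,\bb]_\alpha$ is obtained by inserting the factor
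$$
\big(b_1(x)-b_1(x-t)\big)^{\alpha_1}\big(b_2(x)-b_2(x+t)\big)^{\alpha_2}
$$
in the integral defining $H$. It is defined on bounded, compactly supported functions, and all operator norms refer to such functions. Note that $[H,\bb]_0=H$. We use the John--Nirenberg inequality in the form
\begin{equation}\label{eq:JN}
\fint_Ie^{c_0|b-b_I|}\le2\qquad\text{if }\|b\|_{BMO}\le1,
\end{equation}
where $b_I=\fint_Ib$ and $c_0>0$ is absolute.

\subsection{Wave packets}
Recall that there are cut-off functions of Gevrey class $2$, that this class is stable under multiplication by real analytic functions, and that its compactly supported members have Fourier transforms of size $O(e^{-c\sqrt{|x|}})$. A \emph{window} is a Schwartz function $\phi$ such that $\hat\phi$ is supported in $(-2^{-16},2^{-16})$ and $|\phi(x)|\le Ce^{-c\sqrt{|x|}}$ for some $C,c>0$. If $\phi$ is a window, so is $x\phi(x)$.

Let $X=\R\times\R\times(0,\infty)$, with points $z=(y,\eta,t)$ and Lebesgue measure $dz$. Let $\gamma=(1,1,-2)$ and $\beta=(1,-1,0)$. Given windows $\phi^1,\phi^2,\phi^3$ and a Borel set $A\subset X$, put
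\begin{gather*}
F_jf(z)=\int f(x)\,e^{i(\gamma_j\eta+\beta_j/t)(y-x)}\phi^j_t(y-x)\,dx,\\
\Lambda_A(f,g,h)=\int_A|F_1f|\,|F_2g|\,|F_3h|\,dz.
\end{gather*}
For fixed $\eta$ and $t$, $F_j$ is the Fourier multiplier with symbol $\hat\phi^j(t(\zeta-\gamma_j\eta)-\beta_j)$.

Suppose that the three windows equal $\phi$, with $\hat\phi\ge0$ and $\hat\phi(0)>0$. A change of variables shows that, on the plane $\zeta_1+\zeta_2+\zeta_3=0$,
$$
\int_0^\infty\!\!\int_\R\prod_{j=1}^3\hat\phi\big(t(\zeta_j-\gamma_j\eta)-\beta_j\big)\,d\eta\,dt=c\,1_{\{\zeta_1>\zeta_2\}},\qquad c>0.
$$
The symbol of $H$ is $-i\pi\sgn(\zeta_1-\zeta_2)$. Hence, for $f,g,h\in C_c^\infty$,
\begin{equation}\label{eq:model}
\Big|\int H(f,g)\,h\Big|\lesssim\int|fgh|+\Lambda_X(f,g,h).
\end{equation}
All estimates for $F_j$ and $\Lambda_A$ below hold for arbitrary windows, with constants depending only on the windows. The functions in them belong to $L^2$.

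Let $I_z=[y-t,y+t]$. For an interval $I$, let $\widehat I=\{z\in X:I_z\subset I\}$. We set
$$
[f]_z=\sup_{I\supset I_z}\fint_I|f|,\qquad [f]_A=\sup_{z\in A}\,[f]_z,\qquad [f]_{2,A}=\big[|f|^2\big]_A^{1/2}.
$$
If $[f]_z>\sigma$, then $I_z$ lies in one component of the open set $\{Mf>\sigma\}$.

The \emph{tent} $T$ with interval $I_T$ and frequency $\xi$, and its lacunary parts, are
$$
T=\{z\in\widehat{I_T}:t|\eta-\xi|\le2\},\qquad
T^j=\{z\in T:|\gamma_jt(\eta-\xi)+\beta_j|>2^{-8}\}.
$$
Define
$$
\size_j(f;A)=\sup_A|F_jf|+\sup_T\Big(\frac1{|I_T|}\int_{A\cap T^j}|F_jf|^2dz\Big)^{1/2}.
$$
Each point of $T$ lies in at least two of $T^1,T^2,T^3$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:tent}
\Lambda_{A\cap T}(f_1,f_2,f_3)\le3\,|I_T|\prod_{j=1}^3\size_j(f_j;A).
\end{equation}

The next statement is the weak $L^2$ case of the generalized Carleson embedding \cite[Theorem 5.1]{DoT}, after the substitution $\eta\mapsto\gamma_j\eta+\beta_j/t$. The parameters $(\alpha,\beta)$ of that paper are $(\frac12,-\frac12)$, $(\frac12,\frac12)$ and $(\frac14,0)$ for $j=1,2,3$, and $b=2^{-8}$.

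\begin{theorem}[Do and Thiele]\label{thm:DT}
For $f\in L^2$, $\sigma>0$ and $j\in\{1,2,3\}$ there are countably many tents $T$ such that $\sum|I_T|\lesssim\sigma^{-2}\|f\|_2^2$ and $\size_j(f;X\setminus\bigcup T)\le\sigma$.
\end{theorem}

We localize in the usual way. Let $\chi_I(x)=(1+(x-c_I)^2/|I|^2)^{-1}$, where $c_I$ is the center of $I$. For $z\in\widehat I$, the function $1/\chi_I(x)$ is a quadratic polynomial in $(y-x)/t$ with bounded coefficients. Therefore
\begin{equation}\label{eq:loc}
|F_jf|\lesssim\sum_{l=0}^2|F_j^{(l)}(\chi_If)|\qquad\text{on }\widehat I,
\end{equation}
where $F_j^{(l)}$ is formed with the window $x^l\phi^j(x)$. If $\emptyset\ne A\subset\widehat I$, then $\|\chi_If\|_1\lesssim|I|\,[f]_A$ and $\|\chi_If\|_2\lesssim|I|^{1/2}[f]_{2,A}$.

\begin{lemma}\label{lem:sum}
Let $A\subset\widehat I$ and $e_j=|I|^{-1/2}\|\chi_If_j\|_2$. Then
$$
\Lambda_A(f_1,f_2,f_3)\lesssim|I|\sum_{n\in\Z}4^n\prod_{j=1}^3\min\big\{\size_j(f_j;A),\,2^{-n}e_j\big\}.
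$$
\end{lemma}

\begin{proof}
By Theorem \ref{thm:DT} and \eqref{eq:loc}, there is a union $O_n$ of tents with $\sum|I_T|\lesssim4^n|I|$ such that $\size_j(f_j;\widehat I\setminus O_n)\le2^{-n}e_j$ for all $j$. We may assume that $O_n$ increases with $n$. The $O_n$ have empty intersection, and the integrand vanishes on $\widehat I\setminus\bigcup O_n$. Apply \eqref{eq:tent} to $A\setminus O_n$ and to each tent of $O_{n+1}$, and sum.
\end{proof}

\subsection{Two consequences}
Let $G$ be the standard Gaussian density, and
$$
Uf(x,\xi,t)=\int f(x')e^{-i\xi x'}G_t(x-x')\,dx'.
$$
Note that
\begin{equation}\label{eq:Ufourier}
|Uf(x,\xi,t)|\le\int|\hat f(\zeta)|\,e^{-t^2(\zeta-\xi)^2/2}\,d\zeta.
\end{equation}
Part $(a)$ of the following lemma is standard. Part $(b)$ lets us show that a size is small using pointwise bounds only.

\begin{lemma}\label{lem:size}
$(a)$ We have $\size_j(f;A)\lesssim[f]_A$.

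$(b)$ Let $[f]_A\le1$, $0<a\le1$ and $\rho\ge1$. Suppose that $|Uf(x,\gamma_j\xi,t)|\le a$ whenever $(y,\eta,t)\in A$, $|x-y|\le\rho t$ and $|\xi-\eta|\le2/t$. Then
$$
\size_j(f;A)^2\lesssim a+e^{-c\sqrt\rho}.
$$
\end{lemma}

\begin{proof}
For $(y,\eta,t)\in A$ and all $x,\xi$ we have
\begin{equation}\label{eq:growth}
|Uf(x,\xi,t)|\lesssim[f]_A\,(1+|x-y|/t).
\end{equation}
So $(a)$ follows from $(b)$ with $a=\rho=1$, by homogeneity.

To prove $(b)$, fix a tent $T$ meeting $A$, with interval $I$ and frequency $\xi$. Let $u(x,t)=Uf(x,\gamma_j\xi,t)$, so that $u_t=tu_{xx}$. For $\sigma>0$, the function $w=(\sigma^2+|u|^2)^{1/2}-\sigma$ satisfies $0\le w\le|u|$ and
$$
tw_{xx}-w_t\ge\frac{\sigma^2\,t|u_x|^2}{(\sigma^2+|u|^2)^{3/2}}.
$$
Multiply by $\chi_I$ and integrate by parts over $\R\times(0,|I|)$. We have $|\chi_I''|\lesssim|I|^{-2}\chi_I$, and $\int|u(x,t)|\chi_I\,dx\lesssim\int|f|\chi_I\lesssim|I|$ for $t\le|I|$. This gives
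\begin{equation}\label{eq:green}
\int_0^{|I|}\!\!\int_\R1_{\{|u|\le\sigma\}}\,|tu_x|^2\,\chi_I(x)\,\frac{dx\,dt}t\lesssim\sigma|I|.
\end{equation}

Let $z\in A\cap T$ and $\vartheta=\gamma_jt(\eta-\xi)+\beta_j\in[-4,4]$. Write $\hat\phi^j(\zeta-\vartheta)=\hat\kappa(\zeta)e^{-\zeta^2/2}$. If $z\in T^j$, write it also as $\hat\nu(\zeta)\,i\zeta e^{-\zeta^2/2}$. Using fixed Gevrey cut-offs, we see that $\kappa$ and $\nu$ are $O(e^{-c\sqrt{|x|}})$ uniformly in $\vartheta$. We have
$$
|F_jf(z)|=|u(\cdot,t)*\kappa_t(y)|,\qquad\text{and}\qquad
|F_jf(z)|=|tu_x(\cdot,t)*\nu_t(y)|\quad\text{on }T^j.
$$
The first formula, the hypothesis and \eqref{eq:growth} give $|F_jf(z)|\lesssim a+e^{-c\sqrt\rho}$. This bounds $\sup_A|F_jf|$, since every point lies in a tent. The second formula gives
$$
|F_jf(z)|^2\lesssim\int|tu_x(x,t)|^2\,|\nu_t(y-x)|\,dx.
$$
Split this integral into the region $|x-y|\le\rho t$, where $|u|\le a$, and the regions $2^{m-1}\rho t<|x-y|\le2^m\rho t$, $m\ge1$, where $|u|\lesssim2^m\rho$. For $s\ge0$ and $t\le|I|$,
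$$
\int_I1_{\{|x-y|\ge st\}}|\nu_t(y-x)|\,dy\lesssim e^{-c\sqrt s}\chi_I(x).
$$
The variable $\eta$ ranges over an interval of length $4/t$. So \eqref{eq:green} yields
$$
\frac1{|I|}\int_{A\cap T^j}|F_jf|^2dz\lesssim a+\sum_{m\ge1}2^m\rho\,e^{-c\sqrt{2^m\rho}}\lesssim a+e^{-c'\sqrt\rho}.\qedhere
$$
\end{proof}

The next lemma is a form of the known estimate with a logarithmic loss.

\begin{lemma}\label{lem:log}
If $\size_1(f;A)\le\mu$ and $\|f\|_\infty\le B\mu$ with $B\ge2$, then
$$
\Lambda_A(f,g,h)\lesssim\mu\,(\log B)^4\,\|g\|_2\|h\|_2.
$$
\end{lemma}

\begin{proof}
We may assume $\mu=1$. Let $\epsilon=1/(10\log B)$. Suppose first that $|g|\le1_{E_2}$ and $|h|\le1_{E_3}$. For dyadic $\delta_2,\delta_3\le1$, let $A'$ be the set of $z\in A$ with $\delta_j/2<[1_{E_j}]_z\le\delta_j$ for $j=2,3$. Then $A'\subset\bigcup\widehat I$, where $I$ runs over the components of $\{M1_{E_2}>\delta_2/2\}\cap\{M1_{E_3}>\delta_3/2\}$, and
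$$
\sum|I|\lesssim(|E_2|/\delta_2)^\theta(|E_3|/\delta_3)^{1-\theta},\qquad0\le\theta\le1.
$$
We have $\min\{\delta,2^{-n}\delta^{1/2}\}\le\delta^{(1+\epsilon)/2}2^{-n(1-\epsilon)}$. So Lemmas \ref{lem:sum} and \ref{lem:size}$(a)$ give
$$
\Lambda_{A'\cap\widehat I}(f,g,h)\lesssim|I|(\delta_2\delta_3)^{\frac{1+\epsilon}2}\sum_{n\in\Z}4^{n\epsilon}\min\{1,2^{-n}B\}\lesssim\epsilon^{-1}|I|(\delta_2\delta_3)^{\frac{1+\epsilon}2}.
$$
Summing over $I$, $\delta_2$ and $\delta_3$, we get $\Lambda_A(f,g,h)\lesssim\epsilon^{-3}|E_2|^\theta|E_3|^{1-\theta}$ for $\theta=\frac12\pm\frac\epsilon4$.

For general $g$, use the decreasing rearrangement to write $g=\sum_{m\in\Z}a_mg_m$, where $|g_m|\le1$, $g_m$ vanishes off a set of measure $2^m$, and $\sum2^ma_m^2\lesssim\|g\|_2^2$. Write $h=\sum a_n'h_n$ in the same way. Then
$$
\Lambda_A(f,g,h)\lesssim\epsilon^{-3}\sum_{m,n}a_ma_n'2^{(m+n)/2}2^{-\epsilon|m-n|/4}\lesssim\epsilon^{-4}\|g\|_2\|h\|_2.\qedhere
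$$
\end{proof}

\section{The general theorem}\label{sec:general}

\subsection{The local estimate}
For a closed set $E\subset\R$, let $X_E=\{z\in X:I_z\cap E\ne\emptyset\}$. Theorem \ref{thm:sparse} will follow from the next result by a stopping time argument.

\begin{theorem}\label{thm:local}
Let $E\subset[0,1]$ be closed, $W=\widehat{[0,1]}\cap X_E$, and $D\ge2$. Suppose that $Mf$, $M_2g$ and $M_2h$ are at most $1$ on $E$, that $\|g\|_2,\|h\|_2\le1$, and that $\|f\|_\infty\le e^D$. Then
$$
\Lambda_W(f,g,h)\lesssim(\log D)^7.
$$
\end{theorem}

Under these hypotheses, Lemmas \ref{lem:size}$(a)$ and \ref{lem:log} and \eqref{eq:loc} give the crude bound
\begin{equation}\label{eq:crude}
\Lambda_{W\cap\widehat I}(f,g,h)\lesssim D^4|I|\qquad\text{for every interval }I.
\end{equation}
We will use it to discard small exceptional sets.

\subsection{Frequencies with few generators}
By the \emph{span} of a list of real numbers $\xi_1,\dots,\xi_n$ we mean the set of sums $\sum\varepsilon_i\xi_i$ with $\varepsilon_i\in\{-1,0,1\}$. The span of the empty list is $\{0\}$. The bound in the following lemma does not involve $\|f\|_\infty$.

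\begin{lemma}\label{lem:span}
Let $E$ be closed and $Mf\le1$ on $E$. Let $L\ge2$ be an integer, $\Gamma$ the span of at most $L$ numbers, and $\ell>0$. Suppose that $A\subset\widehat I\cap X_E$ and that each $z\in A$ satisfies
$$
\dist(\eta,\Gamma)\le L/t\qquad\text{or}\qquad2^{-L}\ell\le t\le\ell.
$$
Then $\Lambda_A(f,g,h)\lesssim(\log L)^5\,|I|\,[g]_{2,A}[h]_{2,A}$.
\end{lemma}

\begin{proof}
By \eqref{eq:loc} we may replace $f$ by $\chi_If$, so that $\|f\|_1\lesssim|I|$.

\emph{Step 1: special scales.} The elements of $\Gamma-\Gamma$ are combinations of the generators with integer coefficients of size at most $2$. By Cramer's rule, any $L+1$ of them, $x_0,\dots,x_L$, satisfy a nontrivial integer relation with coefficients of size at most $B=2^LL!$. Thus we cannot have $0<|x_{m+1}|\le|x_m|/(3B)$ for all $m$. Selecting greedily from the top, we see that the positive elements of $\Gamma-\Gamma$ lie in at most $L$ intervals of the form $(a/(3B),a]$.

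Call a power of two $s$ \emph{special} if $2^{-L-1}\ell\le s\le2\ell$, or if $1/2\le s|x|\le200L$ for some $x\in\Gamma-\Gamma$. There are $K\lesssim L^3$ special numbers $s_1>\dots>s_K$. Put $s_0=\infty$ and $s_{K+1}=0$.

Suppose that $s_k>2s_{k+1}$. Any run of consecutive special numbers then lies on one side of this gap. Hence $(s_{k+1},s_k]$ misses $[2^{-L}\ell,\ell]$, and each $x\in\Gamma-\Gamma$ satisfies $|x|\le1/s_k$ or $|x|\ge100L/s_{k+1}$. Let $\Gamma_k$ be a maximal subset of $\Gamma$ with mutual distances greater than $1/s_k$. Then $\Gamma_k$ is $100L/s_{k+1}$-separated (a single point if $k=K$), and
\begin{equation}\label{eq:gap}
\dist(\eta,\Gamma_k)\le2L/t\qquad\text{for }z\in A\text{ with }s_{k+1}<t\le s_k.
\end{equation}

Write $f=\sum_{k=0}^Kf_k$, where $f_k$ is the restriction of $f$ to $\{s_{k+1}<\dist(\cdot,E)\le s_k\}$, and $E$ itself is assigned to $k=K$.

\emph{Step 2: the scales $t\le s_{k+1}$.} If $z\in A$ and $f_k(x)\ne0$, then $s_{k+1}\le|x-y|+t$. Hence
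$$
|F_1f_k(z)|\lesssim\frac t{s_{k+1}}\int|f_k(x)|\,\frac1t\Big(1+\frac{|x-y|}t\Big)^{-2}dx.
$$
For the same $y$ and $t$, Plancherel's theorem gives $\int_\R|F_2g||F_3h|\,d\eta\lesssim t^{-1}[g]_{2,A}[h]_{2,A}$. Thus these scales contribute $\lesssim\|f_k\|_1[g]_{2,A}[h]_{2,A}$ to $\Lambda_A(f_k,g,h)$.

\emph{Step 3: the scales $t>s_{k+1}$.} We claim that, if $A'\subset A\cap\{t>s_{k+1}\}$ and $[f_k]_{A'}\le\mu$ with $L^{-3}\le\mu\le1$, then
\begin{equation}\label{eq:claim}
\Lambda_{A'}(f_k,g,h)\lesssim\mu\,(\log L)^4\|g\|_2\|h\|_2\qquad\text{for all }g,h\in L^2.
\end{equation}
Note that $\size_1(f_k;A')\lesssim\mu$.

Consider first the part where $t>s_k$. Cut the $\eta$-axis into intervals of length $1/s_k$. On the piece with center $\eta_0$, the operator $F_j$ only sees frequencies within $4/s_k$ of $\gamma_j\eta_0$. There we may replace $g$ and $h$ by their Fourier restrictions to these intervals, which have bounded overlap as $\eta_0$ varies. We may also replace $f_k$ by $f_k*(e^{i\eta_0\cdot}\psi_{s_k})$, where $\psi$ is a fixed Schwartz function with $\hat\psi=1$ on $[-4,4]$. This convolution is $O(1)$. Indeed, an interval of length $s_k$ on which $f_k$ does not vanish is within $s_k$ of $E$, so the average of $|f_k|$ over it is $O(1)$. Lemma \ref{lem:log} on each piece, followed by the Cauchy--Schwarz inequality, gives \eqref{eq:claim} for this part.

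Now let $s_{k+1}<t\le s_k$. If $s_k=2s_{k+1}$, use $|F_1f_k|\lesssim\mu$ and Plancherel's theorem. Otherwise use \eqref{eq:gap}. On the regions $|\eta-\omega|\le2L/t$, $\omega\in\Gamma_k$, each $F_j$ sees pairwise disjoint sets of frequencies. So it suffices to treat one $\omega$. Put $\theta=t(\eta-\omega)$ and
$$
\Theta_j=\{|\theta|\le2L:|\gamma_j\theta+\beta_j|>2^{-8}\}.
$$
By Plancherel's theorem,
$$
\int_{\{\theta\in\Theta_j\}}|F_jv|^2dz\lesssim\|v\|_2^2\int_{\Theta_j}\frac{d\theta}{|\gamma_j\theta+\beta_j|}\lesssim\log L\,\|v\|_2^2.
$$
This and $|F_1f_k|\lesssim\mu$ handle $\theta\in\Theta_2\cap\Theta_3$. If $\theta\notin\Theta_2$, then $|\theta|\le2$ and $\theta\in\Theta_1\cap\Theta_3$. On this part of $A'$, the measure $|F_1f_k|^2dz$ projects to a Carleson measure in $(y,t)$ of norm $\lesssim\mu^2$, by the definition of size. Also $|F_2g(z)|\lesssim\inf_{I_z}Mg$. By Carleson's embedding theorem, $F_1f_k\cdot F_2g$ has $L^2$ norm $\lesssim\mu\|g\|_2$ there, and we pair it with $F_3h$. The case $\theta\notin\Theta_3$ is the same. This proves \eqref{eq:claim}.

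\emph{Step 4: summation.} Normalize $[g]_{2,A}=[h]_{2,A}=1$. By \eqref{eq:loc}, if $A'\subset\widehat J$ then the right side of \eqref{eq:claim} can be replaced by $\mu(\log L)^4|J|$. For each dyadic $\mu\in[L^{-3},1]$, apply this to the points with $\mu/2<[f_k]_z\le\mu$ and to the components $J$ of $\{Mf_k>\mu/2\}$. These components have total length $\lesssim\|f_k\|_1/\mu$. For the remaining points take $\mu=L^{-3}$ and $J=I$. Together with Step 2, this gives
$$
\Lambda_A(f_k,g,h)\lesssim(\log L)^5\big(\|f_k\|_1+L^{-3}|I|\big).
$$
Now sum over $k$.
\end{proof}

\subsection{Selecting the generators}
From here to the end of its proof, we work under the hypotheses of Theorem \ref{thm:local}. We may assume that $f\ge0$ and that $D$ is a large power of two. Set
$$
R=D^8,\qquad\lambda=R^{-3},\qquad d=R^8,\qquad L=d^3.
$$

Consider the standard dyadic grid and the grid $\{2^k([0,1)+m+(-1)^k/3):k,m\in\Z\}$. For each $z$, at least one of them contains an interval $Q_z\ni y$ with
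$$
Rt\le|Q_z|<2Rt,\qquad\dist(y,Q_z^c)\ge|Q_z|/6.
$$
We fix one grid and keep only the $z\in W$ for which it has this property. By monotone convergence we may also assume $t\ge t_0$ for some $t_0>0$. Let $\cQ$ be the finite family of grid intervals $Q$ that meet $E$ and satisfy $t_0\le|Q|\le R$. It contains every $Q_z$, and its union $Q_0$ has measure at most $2R$. The averages of $f$, $|g|^2$ and $|h|^2$ over any $Q\in\cQ$ are at most $1$.

We say that $(x,\xi)$ is \emph{near} $z$ if $|x-y|\le Rt/100$ and $|\xi-\eta|\le2/t$. In that case $\dist(x,Q_z^c)\ge|Q_z|/7$, and Gaussian decay gives
\begin{equation}\label{eq:tail}
\int|v(x')|\min\big\{G_t(x-x'),G_t(|Q_z|/20)\big\}\,dx'\le e^{-R}\,[v]_z.
\end{equation}
In particular, $|Uv(x,\cdot,t)|\le e^{-R}[v]_z$ if $v$ vanishes on $Q_z$.

Let $\mathcal L(Q)$ be the class of complex functions with Lipschitz constant at most $1/|Q|$ that vanish within distance $|Q|/12$ of $Q^c$. They are bounded by $1/2$. Call $\xi$ \emph{large} for $Q$ if
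$$
\Big|\int f(x)u(x)e^{-i\xi x}dx\Big|>\lambda|Q|\qquad\text{for some }u\in\mathcal L(Q).
$$

We attach a list of frequencies to each $Q\in\cQ$, going through $\cQ$ in order of decreasing length. The interval $Q$ starts with the list of its parent, or with the empty list if it is maximal. As long as the list has fewer than $d$ entries and some $\xi$, large for $Q$, is at distance more than $L/|Q|$ from its span, we append $\xi$ and call $(Q,\xi)$ an \emph{event}. Let $n(Q)$ be the final length of the list. For $i\le n(Q)$, let $\Gamma_i(Q)$ be the span of its first $i$ entries.

\begin{lemma}\label{lem:chang}
$(a)$ The union of the $Q\in\cQ$ with $n(Q)=d$ has measure $\lesssim D^{-7}$.

$(b)$ Let $W'$ be the set of $z\in W$ with $n(Q_z)<d$ and $\dist(\eta,\Gamma_{n(Q_z)}(Q_z))>L/t$. Then $\size_1(f;W')\lesssim D^{-4}$.
\end{lemma}

\begin{proof}
$(a)$ Fix a probability density $\varphi$ of Gevrey class $2$ supported in $[-1,1]$. For an event $e=(Q,\xi)$, write $Q_e=Q$ and choose $u_e\in\mathcal L(Q)$ with $\Re\int fu_ee^{-i\xi x}dx>\lambda|Q|$. Put $v_e=u_e*\varphi_{\lambda|Q|/2}$ and $a_e=\Re(v_ee^{-i\xi x})$. Then $v_e$ is supported in $Q$, $|v_e|\le1/2$, and $|v_e-u_e|\le\lambda/2$. Hence $\int fa_e\ge\lambda|Q|/2$.

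Form the Riesz product $\Pi=\prod_e(1+\lambda a_e)$. We have $\log(1+s)\ge s-s^2$ for $|s|\le1/2$. Also $f\log\Pi\le Df+\Pi$, because $0\le f\le e^D$. Therefore
\begin{equation}\label{eq:entropy}
\frac{\lambda^2}4\sum_e|Q_e|\le\int_{Q_0}f\log\Pi\le D|Q_0|+\int_{Q_0}\Pi.
\end{equation}

We show that $\int_{Q_0}\Pi\le2|Q_0|$. Write $\Pi=1+\lambda\sum_ea_e\Pi_e$, where $\Pi_e$ is the product over the events selected before $e$. Fix $e=(Q,\xi)$. On $Q$, only the events $e'$ that precede $\xi$ in the list of $Q$ contribute to $\Pi_e$. So $a_e\Pi_e$ is a combination, with coefficients at most $1$, of at most $3^d$ terms $V(x)e^{i\zeta x}$. Here $|\zeta|>L/|Q|$, and $V$ is the product of $v_e$ and fewer than $d$ functions $v_{e'}$, up to conjugations.

Let $\mathsf w(\zeta)=\exp(c\sqrt{\lambda|Q||\zeta|})$ with $c$ small. This weight is submultiplicative. Since $|Q_{e'}|\ge|Q|$, the decay of $\hat\varphi$ gives
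$$
\|\mathsf w\hat v_e\|_\infty\lesssim|Q|,\qquad
\|\mathsf w\hat v_{e'}\|_1\lesssim\|\hat u_{e'}\|_1\lesssim\|u_{e'}\|_2^{1/2}\|\partial_xu_{e'}\|_2^{1/2}\lesssim1.
$$
Thus $\|\mathsf w\hat V\|_\infty\le C^d|Q|$. As $\sqrt{\lambda L}=dR^{5/2}$, we obtain
$$
\Big|\int a_e\Pi_e\Big|\le(3C)^de^{-c\sqrt{\lambda L}}|Q|\le|Q|/d.
$$
No point lies in more than $d$ of the $Q_e$, counted with multiplicity. So $\int_{Q_0}\Pi\le2|Q_0|$.

Now \eqref{eq:entropy} gives $\sum_e|Q_e|\lesssim DR\lambda^{-2}=DR^7$. Each point of the union in $(a)$ lies in $d=R^8$ of the $Q_e$, and $(a)$ follows.

$(b)$ Let $z\in W'$ and $Q=Q_z$, and let $(x,\xi)$ be near $z$. The distance from $\xi$ to $\Gamma_{n(Q)}(Q)$ exceeds $(L-2)/t>L/|Q|$. So $\xi$ is not large for $Q$. Let $u=(G_t(x-\cdot)-G_t(|Q|/20))_+$. Then $t^2|Q|^{-1}u\in\mathcal L(Q)$. With \eqref{eq:tail} we get
$$
|Uf(x,\xi,t)|\le\lambda|Q|^2t^{-2}+e^{-R}\le5/R.
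$$
Lemma \ref{lem:size}$(b)$ gives $\size_1(f;W')\lesssim R^{-1/2}=D^{-4}$.
\end{proof}

\subsection{Orthogonality between generations}
Lemma \ref{lem:span} can be applied for each value of $n(Q_z)$, but there are $d$ such values. To sum over them we decompose $g$ and $h$.

For $0\le i\le d$, let $\cJ_i$ be the family of maximal $J\in\cQ$ with $n(J)\ge i$. Let $j\in\{2,3\}$. For $0\le i\le d-2$ and $J\in\cJ_{i+1}$, put
$$
N_i=e^{4(i+1)d},\qquad\Omega_{i,J}=\{\zeta:\dist(\zeta,\gamma_j\Gamma_i(J))\le N_i/|J|\},
$$
and define $S_{i,J}$ by $\widehat{S_{i,J}v}=1_{\Omega_{i,J}}\widehat{1_Jv}$. Let $P_iv$ equal $S_{i,J}v$ on each $J\in\cJ_{i+1}$, and equal $v$ elsewhere. Finally, let $P_{-1}=0$ and $P_{d-1}=\mathrm{Id}$. Each $P_i$ is self-adjoint on $L^2$, with $0\le P_i\le\mathrm{Id}$. We always take $j=2$ when these operators act on $g$, and $j=3$ when they act on $h$.

The function $\Xi=\sum_{i,J}(|S_{i,J}g|^2+|S_{i,J}h|^2)$ has integral at most $2d$. For $0\le n<d$ let
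$$
A_n=\big\{z\in W:\ n(Q_z)=n,\ \dist(\eta,\Gamma_n(Q_z))\le L/t,\ [\Xi]_z\le d^2\big\},
$$
and let $A=\bigcup_nA_n$. For $v\in\{g,h\}$ we then have
\begin{equation}\label{eq:avg}
[S_{i,J}v]_{2,A}\le d,\qquad[P_iv]_{2,A}\le2d.
\end{equation}
Let $C_i$ be the set of $z\in A$ such that $Q_z\subset J$ for some $J\in\cJ_i$, and
$$
\dist(\eta,\Gamma_i(J))\le L/t\qquad\text{or}\qquad t\ge2^{-L}|J|.
$$
Note that $A_i\subset C_i$.

\begin{lemma}\label{lem:orth}
Let $(v,j)$ be $(g,2)$ or $(h,3)$, and let $-1\le i\le k\le d-1$. Then
\begin{enumerate}
\item[$(a)$] $\|(P_k-P_i)v\|_2^2\le\langle(P_k-P_i)v,v\rangle+Ce^{-d}$;
\item[$(b)$] $\size_j\big(v-P_kv;\ \bigcup_{n\le k}A_n\big)\le e^{-D^3}$;
\item[$(c)$] $\size_j\big(P_iv;\ \bigcup_{n>k}A_n\setminus C_{k+1}\big)\le e^{-D^3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e_\zeta(x)=e^{i\zeta x}$. Since $|\widehat{1_J}(\zeta)|\le2/|\zeta|$,
\begin{equation}\label{eq:exp}
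\|1_Je_\zeta-S_{k,J}e_\zeta\|_2\lesssim\Big(\frac{|J|}{N_k}\Big)^{1/2}
\quad\text{if }\dist(\zeta,\gamma_j\Gamma_k(J))\le\frac{N_k}{2|J|}.
\end{equation}
By the Cauchy--Schwarz inequality, for any $w\in L^2$,
\begin{equation}\label{eq:wiener}
\|\widehat{S_{i,J}w}\|_1\lesssim(3^dN_i/|J|)^{1/2}\|w\|_{L^2(J)}.
\end{equation}

$(a)$ We may assume $i<k$. We claim that $\|(\mathrm{Id}-P_k)P_i\|\lesssim e^{-d}$. This is trivial if $i=-1$ or $k=d-1$. Otherwise $(\mathrm{Id}-P_k)P_iw$ is supported on the intervals $J'\in\cJ_{k+1}$. Each $J'$ lies in some $J\in\cJ_{i+1}$, and $\Gamma_i(J)\subset\Gamma_k(J')$. On $J$, the function $P_iw$ is a superposition of the $e_\zeta$ with $\zeta\in\Omega_{i,J}$, and \eqref{eq:exp} applies on $J'$ to each of them. By \eqref{eq:wiener},
$$
\|(\mathrm{Id}-P_k)P_iw\|_{L^2(J')}^2\lesssim\frac{3^dN_i}{N_k}\,\frac{|J'|}{|J|}\,\|w\|_{L^2(J)}^2.
$$
Summing over $J'$ proves the claim. Now expand $(P_k-P_i)^2$, and use $P_k^2\le P_k$, $P_i^2\le P_i$ and $P_kP_i=P_i+O(e^{-d})$.

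$(b)$ We may assume $0\le k\le d-2$. Let $w=v-P_kv$, let $z\in A_n$ with $n\le k$, and let $Q=Q_z$. Each $J\in\cJ_{k+1}$ is either disjoint from $Q$ or contained in it, and in the second case $\Gamma_n(Q)\subset\Gamma_k(J)$. Hence $\|w\|_{L^2(Q)}\le\|v\|_{L^2(Q)}$, so that $|\widehat{1_Qw}|\le|Q|$ everywhere. If $\dist(\zeta,\gamma_j\Gamma_n(Q))\le N_k/(2|Q|)$, then \eqref{eq:exp} gives the better bound
$$
|\widehat{1_Qw}(\zeta)|\le\sum_{J\subset Q}\big|\langle1_Jv,\,1_Je_\zeta-S_{k,J}e_\zeta\rangle\big|\lesssim N_k^{-1/2}|Q|.
$$
If $(x,\xi)$ is near $z$, this covers all $\zeta$ within $L/t$ of $\gamma_j\xi$. So \eqref{eq:Ufourier} gives $|U(1_Qw)(x,\gamma_j\xi,t)|\le e^{-d}$. By \eqref{eq:tail} and \eqref{eq:avg}, it follows that $|Uw(x,\gamma_j\xi,t)|\lesssim de^{-R}$. Lemma \ref{lem:size}$(b)$, applied to $w/(3d)$, bounds the size by $Cde^{-c\sqrt R}$. This is at most $e^{-D^3}$, since $\sqrt R=D^4$.

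$(c)$ We may assume $0\le i\le k\le d-2$. Let $z\in A_n\setminus C_{k+1}$ with $n>k$. Then $Q_z\subset J'\subset J$ for some $J'\in\cJ_{k+1}$ and $J\in\cJ_{i+1}$. Since $z\notin C_{k+1}$, we have $t<2^{-L}|J|$ and $\dist(\eta,\Gamma_i(J))>L/t$. Also $N_i\le2^L$, so $N_i/|J|\le1/t$. If $(x,\xi)$ is near $z$, it follows that $\dist(\gamma_j\xi,\Omega_{i,J})\ge(L-3)/t$. By \eqref{eq:Ufourier} and \eqref{eq:wiener},
$$
|U(S_{i,J}v)(x,\gamma_j\xi,t)|\lesssim(3^d2^L)^{1/2}e^{-(L-3)^2/2}\le e^{-L}.
$$
The function $P_iv-S_{i,J}v$ vanishes on $Q_z$. So $|U(P_iv)(x,\gamma_j\xi,t)|\lesssim de^{-R}$ by \eqref{eq:tail} and \eqref{eq:avg}, and we conclude as in $(b)$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:local} and \ref{thm:sparse}}

\begin{proof}[Proof of Theorem \ref{thm:local}]
A point of $W\setminus A$ satisfies $n(Q_z)=d$, or $[\Xi]_z>d^2$, or $z\in W'$. The points of the first two kinds contribute $O(1)$, by \eqref{eq:crude}, Lemma \ref{lem:chang}$(a)$ and the bound $|\{M\Xi>d^2\}|\lesssim1/d$. The set $W'$ contributes $O(1)$ by Lemmas \ref{lem:chang}$(b)$ and \ref{lem:log}. It remains to bound $\Lambda_A(f,g,h)$.

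For a dyadic block of integers $B\subset\{0,\dots,d-1\}$, let $\Delta_B=P_{\max B}-P_{\min B-1}$. Over the blocks of a given length, Lemma \ref{lem:orth}$(a)$ telescopes. Hence
\begin{equation}\label{eq:RM}
\sum_B\big(\|\Delta_Bg\|_2^2+\|\Delta_Bh\|_2^2\big)\lesssim\log d.
\end{equation}
The square $\{0,\dots,d-1\}^2$ is partitioned by fewer than $3d$ sets $B\times B'$, where either $B=B'$ is a singleton, or $B$ and $B'$ are the two halves of a dyadic block, in either order. Thus
$$
\Lambda_A(f,g,h)\le\sum_{(B,B')}\Lambda_A(f,\Delta_Bg,\Delta_{B'}h).
$$
Fix a pair, and put $v=\Delta_Bg$, $w=\Delta_{B'}h$ and $k=\max\{\min B,\min B'\}$.

One of the two blocks starts at $k$. By Lemma \ref{lem:orth}$(b)$, the corresponding function has size at most $\sigma=2e^{-D^3}$ on $\bigcup_{n<k}A_n$. One of the two blocks ends at or before $k$. By Lemma \ref{lem:orth}$(c)$, the corresponding function has size at most $\sigma$ on $\bigcup_{n>k}A_n\setminus C_{k+1}$. By Lemma \ref{lem:sum} with $I=[0,1]$, these two sets contribute at most a constant times
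$$
\sum_{m\in\Z}\min\{2^m,e^D\}\min\{\sigma,2^{-m}\}\lesssim e^D\sigma^{1/2}\le1/d
$$
to $\Lambda_A(f,v,w)$. The rest of $A$ lies in $C_k\cup C_{k+1}$.

Let $i\in\{k,k+1\}$ and $u=|v|^2+|w|^2$. By \eqref{eq:avg}, $[u]_A\le32d^2$. For each $J\in\cJ_i$, Lemma \ref{lem:span} applies to the points of $C_i$ with $Q_z\subset J$, with $\Gamma=\Gamma_i(J)$ and $\ell=|J|$. For the points with $[u]_z\le d^{-2}$, we use it with $I=J$ and recall that $\sum|J|\le2R\le d$. For the points with $\tau<[u]_z\le2\tau$, where $\tau\ge d^{-2}$ is dyadic, we use it on the intersections of the $J$ with the components of $\{Mu>\tau\}$. These have total length $\lesssim\|u\|_1/\tau$. There are $O(\log d)$ values of $\tau$, so
$$
\Lambda_{C_i}(f,v,w)\lesssim(\log D)^6\big(\|v\|_2^2+\|w\|_2^2+1/d\big).
$$
Each block occurs in a bounded number of pairs. Summing over the pairs and using \eqref{eq:RM}, we get $\Lambda_A(f,g,h)\lesssim(\log D)^7$.
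\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sparse}]
We first note a variant of Theorem \ref{thm:local}. If the two hypotheses on $f$ are replaced by $M_pf\le1$ on $E$, then
\begin{equation}\label{eq:localp}
\Lambda_W(f,g,h)\lesssim(\log p')^7.
\end{equation}
Indeed, let $f^{(0)}=f1_{\{|f|\le e^{p'}\}}$, and let $f^{(m)}=f1_{\{e^{mp'}<|f|\le e^{(m+1)p'}\}}$ for $m\ge1$. For $m\ge1$ we have $e^m|f^{(m)}|\le|f|^p$. So every $e^mf^{(m)}$ satisfies the hypotheses of Theorem \ref{thm:local} with $D=2(m+1)p'$, and we sum over $m$.

Both sides of the inequality in Theorem \ref{thm:sparse} are continuous on $L^3\times L^3\times L^3$. By \eqref{eq:model}, it suffices to bound $\Lambda_X(f_1,f_2,f_3)$ for $f_j\in C_c^\infty$. Let $(p_1,p_2,p_3)=(p,2,2)$ and $\cM=\cM_{p,2,2}(f_1,f_2,f_3)$. For a standard dyadic interval $I$, put
$$
\langle f_j\rangle_I=|I|^{-1/p_j}\|\chi_I^2f_j\|_{p_j},\qquad Y_I=\{z:y\in I,\ t\le2|I|\}\subset\widehat{5I},
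$$
where $5I$ is taken closed. We have $\chi_I^2\lesssim\sum_{m\ge0}2^{-4m}1_{2^mI}$ and $\sum1/p_j\le2$. Multiplying out and passing to the largest of the three dilates gives $\prod_j\langle f_j\rangle_I\lesssim\inf_I\cM$.

Let $E$ be the set of $x\in5I$ with $M_{p_j}(\chi_I^2f_j)(x)\le C_0\langle f_j\rangle_I$ for all $j$. It is closed, and $|I\setminus E|\le|I|/2$ if $C_0$ is a large absolute constant. Let $\mathcal C(I)$ consist of the maximal dyadic subintervals of $I$ that miss $E$. Suppose that $z\in Y_I$ lies in no $Y_J$ with $J\in\mathcal C(I)$. Then the dyadic interval $I'\ni y$ with $|I'|<t\le2|I'|$ meets $E$, so $z\in X_E$. Apply \eqref{eq:loc} twice to each function, and then \eqref{eq:localp} rescaled to $5I$. This gives
$$
\Lambda_{Y_I\setminus\bigcup_{J\in\mathcal C(I)}Y_J}(f_1,f_2,f_3)\lesssim(\log p')^7|I|\inf_I\cM\lesssim(\log p')^7\int_{I\setminus\bigcup\mathcal C(I)}\cM.
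$$
Iterating on the intervals of $\mathcal C(I)$ exhausts $Y_I$, and the domains of integration on the right are disjoint. Hence $\Lambda_{Y_I}(f_1,f_2,f_3)\lesssim(\log p')^7\int_I\cM$. Take $I=[-2^m,0)$ and $I=[0,2^m)$, and let $m\to\infty$.
\end{proof}

\section{Divergence}\label{sec:example}

\subsection{The construction}
All our lower bounds come from one family of examples.

\begin{proposition}\label{prop:example}
Let $K$ be a large even integer. There are $f\in C_c^\infty(0,1)$ and $g\in C_c^\infty(-2,3)$ with
$$
\|f\|_1\le1,\qquad\|f\|_\infty\le e^{K^2},\qquad\|g\|_\infty\le1,
$$
such that $|H(f,g)|\gtrsim\log K$ on $[0,1]$ outside a set of measure $O((\log K)^{-2})$. Moreover, there is $\bb$ with $\|b_1\|_{BMO},\|b_2\|_{BMO}\lesssim1$ such that, for every $\alpha$,
$$
|[H,\bb]_\alpha(f,g)|\gtrsim(K^2/2)^{\alpha_1}\log K
$$
on a subset of $[0,1]$ of measure at least $1/20$.
\end{proposition}

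\begin{proof}
Let $N=K^2$ and $\ell_j=N^{-j}$, and write $x_j=x/\ell_j$. Let $\mathsf e$ be the $1$-periodic function equal to $e^{i\pi s}$ for $-1/2\le s<1/2$. Put $g_0=1$ and, for $1\le j\le K$,
$$
g_j(x)=\prod_{m=1}^j\mathsf e(x_m),\qquad
\sigma_j(y)=g_{j-1}(2y)\,\overline{g_{j-1}(y)}\,1_{[0,1]}(y).
$$
With $Y_j=\ell_j(\Z+\frac12)$, define the measures of total variation one
$$
\mu_j=\ell_j\sum_{y\in Y_j}\sigma_j(y)\,\delta_y,\qquad\mu=\frac1K\sum_{j=1}^K\mu_j.
$$
For a measure we write $H(\mu,g)(x)=\int g(2x-y)(x-y)^{-1}d\mu(y)$. Call $x\in[0,1]$ \emph{regular} if $\dist(x,\frac14\ell_{j-1}\Z)\ge\ell_j$ for $1\le j\le K+1$. The other points of $[0,1]$ have measure $O(1/K)$.

\emph{Step 1: one level.} Fix a regular $x$ and $j\le K$. If $y\in Y_j$ and $m>j$, then $y/\ell_m\in\Z$. So
$$
g_K(2x-y)=g_{j-1}(2x-y)\,\mathsf e(2x_j-\tfrac12)\prod_{m=j+1}^K\mathsf e(2x_m),\qquad y\in Y_j.
$$
Let $\Psi(y)=\sigma_j(y)g_{j-1}(2x-y)$, so that $\Psi(x)=g_{j-1}(2x)$. The linear phases in $\Psi$ cancel, so $\Psi$ is piecewise constant. Its jumps lie in $[0,1]\cap(Z\cup(2x-Z))$, where $Z=\frac14\ell_{j-1}\Z$. They are at distance at least $\ell_j$ from $x$. With symmetric summation,
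$$
\ell_j\sum_{y\in Y_j}\frac{\Psi(y)}{x-y}=-\pi\tan(\pi x_j)\,\Psi(x)+\ell_j\sum_{y\in Y_j}\frac{\Psi(y)-\Psi(x)}{x-y}.
$$
The last term is a Riemann sum for an integral equal to $H(\sigma_j,g_{j-1})(x)$. The integrand has total variation
$$
\lesssim\ell_j^{-1}+\ell_{j-1}^{-1}\log(e/\ell_{j-1})\lesssim\ell_j^{-1},
$$
because $K\log N\le N$. So the error of the Riemann sum is $O(1)$.

For $s\notin\frac12\Z$ we have $\overline{\mathsf e(s)}\,\mathsf e(s-\frac12)=-i\sgn\sin(2\pi s)$. We conclude that
\begin{equation}\label{eq:level}
H(\mu_j,g_K)(x)=-i\pi\,g_K(2x)\,V(x_j)+O\big(1+|H(\sigma_j,g_{j-1})(x)|\big),
\end{equation}
where $V(s)=-\sgn(\sin4\pi s)\tan\pi s$. The unimodular factor $g_K(2x)$ does not depend on $j$. The function $V$ is $1$-periodic. It equals $|\tan\pi s|$ on $(\frac14,\frac34)$, and $|V|\le1$ on the rest of $[0,1]$. Thus its singularity is positive on both sides.

\emph{Step 2: averaging the levels.} Let $V_j(x)$ be the essential infimum of $\min\{V,\sqrt K\}$ over the interval $[m/N,(m+1)/N)$, $m\in\Z$, that contains $x_j$. It depends only on the $(j+1)$st digit of $x$ in base $N$. So the $V_j$ are independent and identically distributed on $[0,1]$. Their mean is $\gtrsim\log K$ and their variance is at most $K$. By Chebyshev's inequality, $K^{-1}\sum_jV(x_j)\gtrsim\log K$ outside a set of measure $O((\log K)^{-2})$.

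On $[0,1]$, $H(\sigma_j,g_{j-1})$ involves only the values of $g_{j-1}$ on $[-1,2]$. By the Lacey--Thiele theorem, $K^{-1}\sum_j|H(\sigma_j,g_{j-1})|$ has norm $O(1)$ in $L^2[0,1]$. So \eqref{eq:level} gives $|H(\mu,g_K)|\gtrsim\log K$ outside a set of measure $O((\log K)^{-2})$.

\emph{Step 3: smoothing.} The atoms of $\mu$ and the jumps of $g_K$ lie in $Z_*=\frac12\ell_K\Z$. Let $\varepsilon=e^{-K^2}$ and $f=\mu*\varphi_\varepsilon$, where $\varphi\le1$ is a smooth probability density supported in $[-1,1]$. If $x$ is regular and $y\in Z_*$, then $|x-y|\ge\ell_{K+1}$ and $\dist(2x-y,Z_*)\ge2\ell_{K+1}$. Hence
$$
|H(f,g_K)(x)-H(\mu,g_K)(x)|\lesssim\varepsilon\,\ell_{K+1}^{-2}\le1.
$$
Let $g$ be $g_K$ times a smooth cut-off that is supported in $(-2,3)\setminus Z_*$ and equals $1$ at the points of $[-1,2]$ at distance at least $\ell_{K+1}$ from $Z_*$. Then $H(f,g)=H(f,g_K)$ at regular points. This proves the first assertion.

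\emph{Step 4: commutators.} Let $B=\log(\ell_{K+1}/\varepsilon)\ge K^2/2$ and
$$
b_1=\min\Big\{B,\ \log^+\frac{\ell_{K+1}}{\dist(\cdot,Z_*)}\Big\}.
$$
Since $\log\dist(\cdot,\Z)\in BMO$, we have $\|b_1\|_{BMO}\lesssim1$. Also $b_1=B$ on the support of $f$, and $b_1=0$ at regular points. Let $b_2$ be the indicator of $\ell_{K+1}([0,\frac12)+\Z)$. Suppose that $x$ is regular and that the fractional part of $x_{K+1}$ lies in $(0.3,0.4)$. Since $Z_*\subset\ell_{K+1}\Z$, we have $b_2(x)-b_2(2x-y)=1$ for all $y$ in the support of $f$. So
$$
[H,\bb]_\alpha(f,g)(x)=(-B)^{\alpha_1}H(f,g)(x),
$$
and the second assertion follows.
\end{proof}

For a Young function $\Phi$, the quotient $\Phi(t)/t$ increases. So the function $f$ above has Luxemburg norm
\begin{equation}\label{eq:orlicznorm}
\|f\|_{L^\Phi[0,1]}\le m_K:=1+e^{-K^2}\Phi(e^{K^2}).
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}$(a)$}
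Denote the functions of Proposition \ref{prop:example} by $f^K,g^K$. They show at once that there is no weak type estimate on $L^1\times L^q$.

Let $\mathbb X$ be the product of the closure of $C_c^\infty(0,1)$ in $L^\Phi[0,1]$ and the space $C_0(-2,3)$. Let $H^*=\sup_\varepsilon|H_\varepsilon|$ and
$$
\mathbb X_n=\big\{(f,g)\in\mathbb X:\ |\{x\in[0,1]:H^*(f,g)(x)\le n\}|\ge1/n\big\}.
$$
For fixed $\varepsilon$ and $x$, the number $H_\varepsilon(f,g)(x)$ is continuous on $\mathbb X$. So $\mathbb X_n$ is closed, by Fatou's lemma.

Suppose that $\mathbb X_n$ has an interior point. We may take it to be a pair $(u,v)$ of smooth, compactly supported functions. For a small $\delta>0$ and all $K$, the pair $(u+\delta f^K/m_K,\,v+\delta g^K)$ then lies in $\mathbb X_n$. Its bilinear Hilbert transform is
$$
H(u,v)+\delta H(u,g^K)+\frac\delta{m_K}H(f^K,v)+\frac{\delta^2}{m_K}H(f^K,g^K).
$$
The first two terms are bounded in $L^2$. The third is bounded in $L^{1,\infty}[0,1]$, because $H(f^K,v)$ differs by $O(\|v'\|_\infty)$ from $v$ times a multiple of the Hilbert transform of $f^K$. The last term tends to infinity in measure on $[0,1]$, because $m_K=o(\log K)$. Since $H^*\ge|H|$, this contradicts the definition of $\mathbb X_n$.

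By Baire's theorem, some $(f,g)\in\mathbb X$ lies in no $\mathbb X_n$. For this pair $H^*(f,g)=\infty$ almost everywhere on $[0,1]$. As $|H_\varepsilon(f,g)|\le\varepsilon^{-1}\|f\|_1\|g\|_\infty$, the divergence takes place as $\varepsilon\to0$. \qed

\section{Applications}\label{sec:applications}

\subsection{Commutators with $BMO$ functions}
We now follow the method of \cite{BMMST}, with Theorem \ref{thm:sparse} in place of a weighted inequality.

\begin{theorem}\label{thm:comm}
Let $\alpha$ be a multi-index and $2<q\le\infty$; if $\alpha=0$ we also allow $q=2$. For $p>1$ close to $1$ and $1/r=1/p+1/q$,
$$
(p')^{\alpha_1}\log p'\ \lesssim\ \sup_{\bb}\big\|[H,\bb]_\alpha\big\|_{L^p\times L^q\to L^{r,\infty}}\ \lesssim\ (p')^{\alpha_1}(\log p')^7.
$$
The supremum is over $\|b_1\|_{BMO},\|b_2\|_{BMO}\le1$, and the constants depend only on $\alpha$ and $q$. The upper bound holds for all $1<p\le5/4$.
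\end{theorem}

\begin{proof}
For the lower bound, apply Proposition \ref{prop:example} with $p'/2\le K^2\le p'$. Then $\|f\|_p\le e$ and $\|g\|_q\le5$.

For the upper bound, let $s=\min\{q,3\}$ and $\mathcal N=(p')^{\alpha_1}(\log p')^7$. We claim that, for bounded, compactly supported $f,g,h$,
\begin{equation}\label{eq:commsparse}
\Big|\int[H,\bb]_\alpha(f,g)\,h\Big|\lesssim\mathcal N\,\|\cM_{p,s,s}(f,g,h)\|_1.
\end{equation}
If $\alpha=0$, this follows from Theorem \ref{thm:sparse}. Otherwise $s>2$. For $w\in\mathbb C^2$ put
$$
f_w=e^{-w_1b_1}f,\qquad g_w=e^{-w_2b_2}g,\qquad h_w=e^{w_1b_1+w_2b_2}h.
$$
Let $c=c(s)>0$ be small. By \eqref{eq:JN}, these are holomorphic $L^3$-valued functions near the polydisc $|w_1|\le c/p'$, $|w_2|\le c$. So $\Psi(w)=\int H(f_w,g_w)h_w$ is holomorphic there, and $\partial^\alpha\Psi(0)$ is the integral in \eqref{eq:commsparse}.

Let $1/p_0=1/p+1/(2p')$, so that $p_0'=2p'$. The product of the averages of $f_w,g_w,h_w$ over an interval $I$ is unchanged when each $b_j$ is replaced by $b_j-(b_j)_I$. So H\"older's inequality and \eqref{eq:JN} give, on the polydisc,
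$$
\cM_{p_0,2,2}(f_w,g_w,h_w)\lesssim\cM_{p,s,s}(f,g,h).
$$
Theorem \ref{thm:sparse} with exponent $p_0$ and Cauchy's integral formula now yield \eqref{eq:commsparse}.

Let $F$ be a bounded set of positive measure on which $|[H,\bb]_\alpha(f,g)|>\tau$. By dilation and homogeneity we may assume $|F|=\|f\|_p=\|g\|_q=1$, and we must show that $\tau\lesssim\mathcal N$. For a large absolute $C$, the set $\Omega=\{M_pf>C\}\cup\{M_sg>C\}$ has measure at most $1/2$. Choose $h$ with $|h|=1_{F\setminus\Omega}$ so that the integral in \eqref{eq:commsparse} is at least $\tau/2$. Only intervals that meet $\Omega^c$ contribute to the maximal function. Hence
$$
\|\cM_{p,s,s}(f,g,h)\|_1\le C\,\|\min\{M_pf,C\}\|_{4/3}\,\|M_sh\|_4\lesssim1,
$$
where we used the weak type $(p,p)$ of $M_p$, together with $p\le5/4$ and $s\le3$.
\end{proof}

\begin{remark}
The last paragraph of the proof shows that the factor $(\log p')^7$ in Theorem \ref{thm:sparse} cannot be replaced by $o(\log p')$. With other H\"older exponents, it also shows that $H$ has no sparse bound with exponents $(1,s,s)$ for any $s<\infty$.
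\end{remark}

\subsection{Orlicz spaces near $L^1$}
The case $\alpha=0$ of the following corollary contains Theorem \ref{thm:main}$(b)$. The case $\alpha=(1,0)$ shows that the $L\log L$ end-point estimate, familiar from commutators of Calder\'on--Zygmund operators, fails for $H$.

\begin{corollary}\label{cor:orlicz}
Let $\alpha$ and $q$ be as in Theorem \ref{thm:comm}, let $1/r=1+1/q$, and let
$$
\Phi(t)=t\,(\log(e+t))^{\alpha_1}(\log\log(e^e+t))^{10}.
$$
If $\|b_1\|_{BMO},\|b_2\|_{BMO}\le1$ and $f$ is supported in $[0,1]$, then
$$
\big\|[H,\bb]_\alpha(f,g)\big\|_{L^{r,\infty}[0,1]}\lesssim\|f\|_{L^\Phi[0,1]}\,\|g\|_{L^q}.
$$
This inequality fails for every Young function $\Phi$ with $\Phi(t)=o\big(t(\log t)^{\alpha_1}\log\log t\big)$.
\end{corollary}

\begin{proof}
The failure follows from Proposition \ref{prop:example} and \eqref{eq:orlicznorm}. For the inequality we use an extrapolation of Yano type, as in \cite{CGMS}. Assume that $\int_0^1\Phi(|f|)\le1$ and $\|g\|_q=1$. Let $f_3=f1_{\{|f|\le e^8\}}$, and let $f_m=f1_{\{e^{2^{m-1}}<|f|\le e^{2^m}\}}$ for $m\ge4$. With $p_m'=2^m$,
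$$
\|f_m\|_1\lesssim2^{-m\alpha_1}m^{-10},\qquad
\|f_m\|_{p_m}\le e\,\|f_m\|_1^{1/p_m}\lesssim2^{-m\alpha_1}m^{-10}.
$$
By Theorem \ref{thm:comm}, the function $u_m=[H,\bb]_\alpha(f_m,g)$ has quasi-norm $\lesssim m^{-3}$ in $L^{r,\infty}[0,1]$. Choose $c$ with $\sum_mc\,m^{-5/4}=1$. Since $r\ge2/3$,
$$
\Big|\Big\{x\in[0,1]:\sum_m|u_m(x)|>\tau\Big\}\Big|\lesssim\sum_m\Big(\frac{m^{-3}}{c\,m^{-5/4}\,\tau}\Big)^r\lesssim\tau^{-r}.\qedhere
$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} I. Assani and Z. Buczolich, \emph{The $(L^1,L^1)$ bilinear Hardy--Littlewood function and Furstenberg averages}, Rev. Mat. Iberoam. \textbf{26} (2010).

\bibitem{BMMST} \'A. B\'enyi, J. M. Martell, K. Moen, E. Stachura and R. H. Torres, \emph{Boundedness results for commutators with BMO functions via weighted estimates: a comprehensive approach}, Math. Ann. \textbf{376} (2020); arXiv:1710.08515.

\bibitem{BG} D. Bilyk and L. Grafakos, \emph{Distributional estimates for the bilinear Hilbert transform}, J. Geom. Anal. \textbf{16} (2006).

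\bibitem{Bou} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{69} (1989).

\bibitem{CGMS} M. J. Carro, L. Grafakos, J. M. Martell and F. Soria, \emph{Multilinear extrapolation and applications to the bilinear Hilbert transform}, J. Math. Anal. Appl. \textbf{357} (2009).

\bibitem{Ch} M.-C. Chang, \emph{A polynomial bound in Freiman's theorem}, Duke Math. J. \textbf{113} (2002).

\bibitem{CRW} R. R. Coifman, R. Rochberg and G. Weiss, \emph{Factorization theorems for Hardy spaces in several variables}, Ann. of Math. \textbf{103} (1976).

\bibitem{CDO} A. Culiuc, F. Di Plinio and Y. Ou, \emph{Domination of multilinear singular integrals by positive sparse forms}, J. Lond. Math. Soc. \textbf{98} (2018).

\bibitem{DD} C. Demeter and F. Di Plinio, \emph{Endpoint bounds for the quartile operator}, J. Fourier Anal. Appl. \textbf{19} (2013).

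\bibitem{DF} F. Di Plinio and A. Fragkos, \emph{The weak-type Carleson theorem via wave packet estimates}, arXiv:2204.08051.

\bibitem{DPT} F. Di Plinio and C. Thiele, \emph{Endpoint bounds for the bilinear Hilbert transform}, Trans. Amer. Math. Soc. \textbf{368} (2016).

\bibitem{DoT} Y. Do and C. Thiele, \emph{$L^p$ theory for outer measures and two themes of Lennart Carleson united}, Bull. Amer. Math. Soc. \textbf{52} (2015).

\bibitem{GT} L. Grafakos and R. H. Torres, \emph{Multilinear Calder\'on--Zygmund theory}, Adv. Math. \textbf{165} (2002).

\bibitem{Kol} A. N. Kolmogorov, \emph{Une s\'erie de Fourier--Lebesgue divergente presque partout}, Fund. Math. \textbf{4} (1923).

\bibitem{Kon} S. V. Konyagin, \emph{On everywhere divergence of trigonometric Fourier series}, Sb. Math. \textbf{191} (2000).

\bibitem{La} M. Lacey, \emph{The bilinear maximal functions map into $L^p$ for $2/3<p\le1$}, Ann. of Math. \textbf{151} (2000).

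\bibitem{LT1} M. Lacey and C. Thiele, \emph{$L^p$ estimates on the bilinear Hilbert transform for $2<p<\infty$}, Ann. of Math. \textbf{146} (1997).

\bibitem{LT2} M. Lacey and C. Thiele, \emph{On Calder\'on's conjecture}, Ann. of Math. \textbf{149} (1999).

\bibitem{NOT} F. Nazarov, R. Oberlin and C. Thiele, \emph{A Calder\'on--Zygmund decomposition for multiple frequencies and an application to an extension of a lemma of Bourgain}, Math. Res. Lett. \textbf{17} (2010).

\end{thebibliography}

\end{document}
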